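\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ez}{\mathbf e_z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title{Asymptotic stability of Hill's vortex receding from a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the axisymmetric Euler equations without swirl in a half-space. We prove that Hill's spherical vortex, placed far from the wall and moving away from it, is asymptotically stable under all perturbations that keep the potential vorticity between its extreme values and are supported in a thin shell around its boundary. The solution sheds a thin tail and converges, in a half-space that follows the vortex, to an exact and slightly smaller Hill's vortex. The radius converges at the sharp rate $t^{-3}$. The admissible data include smooth compactly supported vorticities. Without the wall the statement is false.
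\end{abstract}

\maketitle

\section{Introduction}

We consider the Euler equations
\begin{equation}\label{euler}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\qquad \nabla\cdot\mathbf v=0,
\end{equation}
for axisymmetric velocity fields without swirl. In cylindrical coordinates we write
\[
\mathbf v=\frac1r\left(-\partial_z\psi\,\mathbf e_r+\partial_r\psi\,\ez\right),\qquad \nabla\times\mathbf v=5r\zeta\,\mathbf e_\theta .
\]
The factor $5$ is only a normalization. Then \eqref{euler} becomes
\begin{equation}\label{transport}
\partial_t\zeta+\mathbf v\cdot\nabla\zeta=0 .
\end{equation}
A steady vortex ring is a solution that translates along the axis without changing shape. The classical example is Hill's vortex \cite{Hill}. Here $\zeta$ is the characteristic function of a ball of radius $a$, and the speed is $\frac23a^2$. We denote by $\mathbf v_a$ its velocity field when the ball is centered at the origin.

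Steady vortex rings exist in great variety. Norbury \cite{Nor} found rings close to Hill's vortex, and Fraenkel and Berger \cite{FB} developed a global theory. Thin rings were constructed by Friedman and Turkington \cite{FT} and, for general vorticity functions, by Cao, Wan, Wang and Zhan \cite{CWWZ}. See \cite{QZ} for a recent continuation result. Amick and Fraenkel \cite{AF} proved the uniqueness of Hill's vortex. Its orbital stability is due to Choi \cite{Choi}, and that of thin rings is treated in \cite{CQYZZ}; see also \cite{GJZ}.

These results do not say whether a flow ever \emph{becomes} a steady ring. For Hill's vortex this question goes back to Moffatt and Moore \cite{MM}. Their linear analysis shows that disturbances of the boundary are swept to the rear stagnation point, where they form a spike. The computations of Pozrikidis \cite{Poz} suggest two outcomes. If the spike points outwards, a tail is shed and a smaller Hill's vortex remains. If it points inwards, irrotational fluid is entrained. The linear problem was revisited in \cite{PE}, and Choi and Jeong \cite{CJ} proved that long filaments form in the nonlinear problem. Nonlinear convergence to a steady Euler flow is known near certain planar flows, such as Couette flow \cite{BM} and the point vortex \cite{IJ}. We know of no such result for a vortex ring.

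The purpose of this paper is to prove one. We let Hill's vortex move away from a plane wall. The image vortex then produces a weak strain, which slowly peels off the outer layer of the vortex. We show that this peeling removes the whole perturbation and prevents entrainment for all time. The erosion of a vortex by an external strain also appears in the model of Childress, Gilbert and Valiant \cite{CGV} for colliding rings. For the opposite orientation, colliding rings with optimal vorticity growth were recently constructed in \cite{Coll}.

Section 2 contains the main theorem and an outline of the argument. Section 3 contains the proof.

\section{Main results}

We write $\nu$ for the measure $r\,dr\,dz$, $B_\delta(x)$ for a ball in $\R^3$, and $\one_\Omega$ for a characteristic function. We solve \eqref{transport} in $\{z>0\}$ with $\mathbf v\cdot\ez=0$ on the wall. This is the same as solving it in $\R^3$ with $\zeta$ odd in $z$. For bounded, compactly supported $\zeta_0$ there is a unique global solution. It is transported by a flow of homeomorphisms, and it is smooth if $\zeta_0$ is smooth \cite{UY,Dan}. The symbol $o(1)$ denotes a quantity that tends to zero as $d\to\infty$, uniformly in time and in the data.

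\begin{theorem}\label{thm}
There are $d_0,C>0$ with the following property. Let $d\ge d_0$ and $\delta=d^{-7}$, and let $\zeta_0$ be any axisymmetric function on $\{z>0\}$ with
\begin{equation}\label{data}
\one_{B_{1-\delta}(d\ez)}\le\zeta_0\le\one_{B_{1+\delta}(d\ez)} .
\end{equation}
Then there are $C^1$ functions $a(t)$, $Z(t)$ with $a(0)=1$, $Z(0)=d$, and constants $a_\infty$, $Z_\infty$, such that the following hold for all $t\ge0$. We put $T=d+t$ and $\Pi_t=\{z\ge Z(t)-\frac54\}$.
\begin{itemize}
\item[(i)] The radius $a(t)$ decreases to $a_\infty$, and
\[
a(t)-a_\infty=\frac{1+o(1)}{80\,Z(t)^3},\qquad \Big|Z(t)-\tfrac23a_\infty^2t-Z_\infty\Big|\le CT^{-2}.
\]
\item[(ii)] In $\Pi_t$ one has $\zeta(t)=\one_{B_{a(t)}(Z(t)\ez)}$ outside a set of measure at most $CT^{-4}\log T$. Moreover $\zeta(t)=1$ in the concentric ball of radius $a(t)-CT^{-8/5}$.
\item[(iii)] The velocity converges to that of an exact Hill's vortex:
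\[
\sup_{x\in\Pi_t}\Big|\mathbf v(x,t)-\mathbf v_{a_\infty}\big(x-(\tfrac23a_\infty^2t+Z_\infty)\ez\big)\Big|\le CT^{-2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Condition \eqref{data} imposes no regularity and no sign on the perturbation inside the shell. It allows Hill's vortex itself, nearby patches with arbitrary boundaries, and smooth data. In the last case a smooth finite-energy flow converges to a discontinuous steady ring. In $\R^3$, the theorem gives solutions that resolve into two Hill's vortices and a remainder. We do not describe the remainder far behind the vortices, and we consider only axisymmetric perturbations.
\end{remark}

\begin{remark}
The wall cannot be removed. In $\R^3$, let $\zeta_0=1$ in $B_{1-\delta}(0)$, $\zeta_0=\frac12$ in the shell $\big||x|-1\big|<\delta$, and $\zeta_0=0$ elsewhere, with $\delta$ small. The energy and the impulse $\int r^2\zeta\,d\nu$ of $\zeta_0$ agree with those of the unit Hill's vortex up to $O(\delta^2)$. Suppose that translates of $\zeta(t)$ converge in $L^1_{\rm loc}$ to $\one_{B_a(0)}$ with $a$ close to $1$. The volume of $\{\zeta=1\}$ is conserved, so $a\le1-\delta$. Hill's vortex has energy proportional to $a^7$ and impulse proportional to $a^5$. Hence the remainder has, in the limit, energy and impulse both comparable to $1-a$. But for $0\le\zeta\le1$ the energy is at most a constant times the impulse to the power $7/5$, by the Hardy--Littlewood--Sobolev inequality in $\R^5$. This is a contradiction.
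\end{remark}

The proof has three parts. First we show that the linearized boundary motion decays exponentially in a weighted space, in the spirit of Pego and Weinstein \cite{PW}. We also show that the linear response to the image strain points \emph{outwards} at the rear at all late times. For this we use the tridiagonal system of Moffatt and Moore and its solvable approximation \cite{MM}, with a rigorous error bound. Second, we compare the solution with the linear response, which has size $f\approx T^{-4}$. We use a weighted energy that needs no regularity of the boundary, together with the symmetrization of Delort \cite{Del}. The difference turns out to be of size $f^{1.55}$ in the energy norm. Third, this gain of a power controls every trajectory that starts in the shell, and shows that each one leaves through the tail.

\section{Proofs}

\subsection{Preliminaries}
A potential vorticity $\Xi$ generates the stream function
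\[
\psi[\Xi](y)=5\int K(y,y')\Xi(y')\,d\nu(y'),\qquad K=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|y-y'|^2}{rr'}\Big),
\]
and the velocity $u[\Xi]=5\int U(y,y')\Xi(y')\,d\nu(y')$. In these kernels $y,y'$ lie in a meridian half-plane. The function $F$ is positive and decreasing. Near $0$ it has the form $F_1(\sigma)\log\sigma+F_2(\sigma)$ with $F_i$ smooth and $F_1(0)=-\frac12$. At infinity $F^{(j)}(\sigma)=O(\sigma^{-3/2-j})$. The formulas in \cite[Section 2]{FS} give
\begin{align}
|U(y,y')|&\lesssim\frac{r'^2}{|y-y'|\,(|y-y'|+r')^2},\label{K1}\\
U(y,y')&=\frac{(y-y')^\perp}{2\pi|y-y'|^2}+O\Big(\frac1r\log\frac{r}{|y-y'|}\Big)\quad\text{if }|y-y'|\le \frac r2,\label{K2}
\end{align}
with a suitable orientation of $\perp$. If $|y-y'|\gtrsim r'$, the derivatives of order $j$ of $U/r'^2$ and of $K/(rr')^2$ are $O(|y-y'|^{-3-j})$. We also use the following inequalities from \cite{FS} and \cite{SY}:
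\begin{gather}
\|u[\Xi]\|_\infty\lesssim\|r^2\Xi\|_{L^1(\nu)}^{1/4}\|\Xi\|_{L^1(\nu)}^{1/4}\|\Xi\|_\infty^{1/2},\label{K3}\\
\frac{|u^r[\Xi](y)|}{r}\lesssim\int_{\R^3}\frac{|\Xi(y')|}{|y-y'|^2}\,dy'.\label{K4}
\end{gather}

Let $\vartheta$ be the angle between $y$ and $\ez$. We use the coordinates
\[
\mu=\cos\vartheta=-\tanh s,\qquad \rho=\sin\vartheta=\operatorname{sech}s,\qquad n=\tfrac13(|y|^3-1).
\]
The front pole is $s=-\infty$ and the rear pole is $s=+\infty$. We have $d\nu=d\mu\,dn=\rho^2ds\,dn$, $\partial_s\mu=-\rho^2$ and $1+\mu=e^{-s}\rho$. A stream function $\psi$ moves particles by $\dot n=\rho^{-2}\partial_s\psi$ and $\dot s=-\rho^{-2}\partial_n\psi$.

Put $B=B_1(0)$. In its own frame, the unit Hill's vortex has stream function $-\rho^2N(n)$. Here $N=\frac12|y|^2(|y|^2-1)$ in $B$ and $N=\frac13(|y|^2-|y|^{-1})$ outside. Its flow is
\begin{equation}\label{hill}
\dot n=-2\mu N(n),\qquad\dot s=N'(n).
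\end{equation}
We have $N=n+O(n^2)$ and $N'=1+O(n)$, and $0<N'\le1$ for $n\ge0$.

Set $k(s)=F(4\sinh^2\frac s2)/2\pi$. This function has a logarithmic singularity at $0$ and decays like $e^{-3|s|/2}$. Since
\[
\frac{|y-y'|^2}{rr'}=4\sinh^2\frac{s-s'}2+\frac{(|y|-|y'|)^2}{rr'},
\]
we have
\begin{equation}\label{Kk}
K(y,y')\le\sqrt{rr'}\,k(s-s'),\quad\text{with equality if }|y|=|y'|.
\end{equation}

\subsection{The linearized problem}
Displace the boundary of $B$ to $n=h(s)$, and put $q=\rho^2h$. To first order, the stream function on the sphere changes by
\[
\cS q=5\sqrt\rho\;k*(\sqrt\rho\,q).
\]
Let $P_l$ be the Legendre polynomials. The functions $\phi_l=\rho^2P_l'(\mu)$, $l\ge1$, form an orthogonal basis of $L^2(ds)$. They satisfy
\[
\phi_l=\frac{l(l+1)}{2l+1}(P_{l-1}-P_{l+1}),\qquad\|\phi_l\|_2^2=\frac{2l(l+1)}{2l+1},\qquad\cS\phi_l=\frac5{2l+1}\phi_l .
\]
The last identity follows by matching the stream functions $|y|^{l+1}\phi_l$ and $|y|^{-l}\phi_l$ across the sphere.

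The linearized equation is $q_\tau=\cA q$, where $\cA=-\partial_s(1-\cS)$. The modes $\phi_1=\rho^2$ and $\phi_2=3\rho^2\mu$ correspond to dilation and translation. Let $\cP$ be the orthogonal projection onto their span, and define
\[
\cA_0=(1-\cP)\cA-\cP .
\]
Put $\varepsilon_l=(2l+1)^{-2}$ and $\gamma_l=\frac12(l-2)(1-\varepsilon_l)$. If $q=\sum_{l\ge3}(-1)^{l+1}\gamma_l^{-1}c_l\phi_l$, then $(1-\cS)q=p[c]$, where
\begin{equation}\label{pc}
p[c]=\sum_l(-1)^{l+1}c_l(P_{l-1}-P_{l+1}),\qquad\partial_sp[c]=\sum_l(-1)^l(c_{l-1}-c_{l+1})\phi_l .
\end{equation}
So on $\ker\cP$ the equation $q_\tau=\cA_0q$ reads
\begin{equation}\label{lattice}
\dot c_l=\gamma_l(c_{l-1}-c_{l+1}),\qquad l\ge3,
\end{equation}
with $c_2=0$.

Let $\varpi=e^{-s}\sqrt\rho$, and let $X^m$ be the space with norm $\|\varpi q\|_{H^m(\R)}$. Write $\cA_0=-\partial_s+\cB$. Then $\cB q$ is $\partial_s\cS q$ plus a combination of $\phi_1,\phi_2$ with coefficients $O(\|q\|_{X^0})$. Differentiating the convolution gives
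\begin{equation}\label{Spt}
|\partial_s^j\cS q(s)|\lesssim\int\sqrt{\rho\rho'}\,k(s-s')\sum_{i\le j}|\partial_s^iq(s')|\,ds'.
\end{equation}
In the next display, and in the proofs of Lemmas \ref{decay} and \ref{envelope}, pointwise bounds are understood to hold for all $s$-derivatives too. By \eqref{Spt},
\begin{equation}\label{gain}
q=O(1/\varpi)\ \Rightarrow\ \cB q=O(e^s\sqrt\rho),\qquad q=O(e^s\sqrt\rho)\ \Rightarrow\ \cB q=O\big(\min\{e^{2s},e^{-s/2}\}\big).
\end{equation}

\begin{lemma}\label{decay}
There is $\kappa\in(0,\frac12)$ such that $\|e^{\tau\cA_0}\|_{X^m\to X^m}\le C_me^{-\kappa\tau}$ for all integers $m\ge-1$ and all $\tau\ge0$.
\end{lemma}

\begin{proof}
We have $\varpi\cS\varpi^{-1}=5\rho\,(e^{-s}k)*$. The Fourier transform of $e^{-s}k$ is a symbol of order $-1$ with real principal part, and $\rho$ decays with all its derivatives. Hence $\varpi\cB\varpi^{-1}$ is bounded on $H^m$, and its symmetric part is compact.

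Also $\varpi(-\partial_s)\varpi^{-1}=-\partial_s-1+\mu/2$, and $-1+\mu/2\le-\frac12$. Thus $\cA_0$ is a compact perturbation of the generator of a semigroup of norm at most $e^{-\tau/2}$. The essential growth bound is therefore at most $-\frac12$ (see \cite[Sections IV.2 and V.3]{EN}). Eigenfunctions lie in every $X^m$, since $\cB$ is bounded. So it suffices to exclude eigenvalues with $\operatorname{Re}\lambda\ge0$.

Let $\cA_0q=\lambda q$ with $\operatorname{Re}\lambda\ge0$. Since $\cP\cA_0=-\cP$, we have $\cP q=0$. Moreover
\[
q(s)=\int_{-\infty}^se^{-\lambda(s-s')}\cB q(s')\,ds'.
\]
Apply \eqref{gain} twice. If $\operatorname{Re}\lambda>0$, we get $q\in L^2$. If $\operatorname{Re}\lambda=0$, we get $q=c\,e^{-\lambda s}+O(e^{-s/2})$ as $s\to+\infty$.

Put $p=(1-\cS)q$, which is orthogonal to $\phi_1$ and $\phi_2$. Multiply the equation by $\bar p$ and integrate over $(-\infty,s_1)$. As $s_1\to\infty$,
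\[
\operatorname{Re}\lambda\,\Big(\int_{-\infty}^{s_1}|q|^2ds-\langle\cS q,q\rangle\Big)+\tfrac12|p(s_1)|^2\to0 .
\]
On $\ker\cP$ we have $1-\cS\ge\frac27$. So $q=0$ if $\operatorname{Re}\lambda>0$.

If $\lambda=i\omega$ with $\omega$ real, the same limit gives $c=0$. Then $q\in L^2$, that is, $\sum|c_l|^2/\gamma_l<\infty$. By \eqref{lattice}, the numbers $x_l=i^lc_l$ satisfy $x_{l-1}+x_{l+1}=v_lx_l$ with $v_l=\omega/\gamma_l$. We may take them real. The quantity $I_l=x_l^2+x_{l+1}^2-v_lx_lx_{l+1}$ satisfies
\[
I_l-I_{l-1}=(v_{l-1}-v_l)x_{l-1}x_l .
\]
Since $v_l$ tends to $0$ monotonically, $I_l$ has a positive limit unless $x\equiv0$. A positive limit contradicts $\sum x_l^2/\gamma_l<\infty$.
\end{proof}

\begin{lemma}\label{envelope}
Let $|\partial_s^jq_0|\le\rho^2$ for $j\le j_0$, where $j_0$ is a large fixed integer. Then, for $j\le2$,
\[
|\partial_s^je^{\tau\cA_0}q_0|\lesssim\Omega(s,\tau):=
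\begin{cases}e^{-\kappa\tau}\rho^2,&s\le0,\\ e^{-\kappa(\tau-s)},&0\le s\le\tau,\\ e^{-2(s-\tau)},&s\ge\tau.\end{cases}
\]
\end{lemma}

\begin{proof}
The solution satisfies
\[
q(s,\tau)=q_0(s-\tau)+\int_0^\tau(\cB q)(s-\tau+\tau',\tau')\,d\tau'.
\]
Lemma \ref{decay} gives $q=O(e^{-\kappa\tau}/\varpi)$. Using \eqref{gain} and this formula twice, we obtain the claim for $s\le\tau$. We also obtain $q=O(e^{-(s-\tau)/2})$ for $s\ge\tau$.

Suppose $q=O(e^{-\beta(s-\tau)})$ for $s\ge\tau$, with $\beta=\frac12$ or $\frac32$. By \eqref{Spt}, $\cB q=O(e^{-s}e^{-\min\{\beta,1\}(s-\tau)})$ in that region. The formula then replaces $\beta$ by $1+\min\{\beta,1\}$. Two such steps give $\beta=2$. Only finitely many derivatives have been used.
\end{proof}

The following weight measures the squared distance to the rear pole, regularized at the width of the linear spike:
\[
b=b(s,\tau)=1+\mu+e^{-2\tau}.
\]
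Note that
\begin{equation}\label{intOmega}
\int_0^\tau\Omega(s,\tau')\,d\tau'\lesssim\rho^2/b .
\end{equation}
A uniform strain has a stream function proportional to $r^2z$. We define the response to a strain switched on at time zero by
\[
q_*(\tau)=\int_0^\tau e^{\tau'\cA_0}(1-\cP)\partial_s\big(\tfrac52\rho^2\mu\big)\,d\tau'.
\]
The next lemma says that its spike points outwards.

\begin{lemma}\label{positive}
There are $c,b_0>0$ such that $q_*\ge c\rho^2/b$ whenever $b\le b_0$.
\end{lemma}

\begin{proof}
In this proof $o(1)$ refers to the limit $b\to0$, in which $\tau\to\infty$ and $\mu\to-1$. Put $X=\frac12\rho e^\tau$. Then $\rho^2/b$ is comparable to $\min\{1,X^2\}$.

Since $\frac52\rho^2\mu=P_1-P_3$, the coefficients of $q_*$ solve \eqref{lattice} with $c_2=1$ and zero initial data. Moreover $p[c]=(1-\cS)q_*-\frac52\rho^2\mu$. By \eqref{intOmega} and \eqref{Spt}, $p[c]-q_*=o(\rho^2/b)$. It therefore suffices to bound $p[c]$ from below.

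\emph{Step 1: the solvable approximation.} If $\varepsilon_l$ is replaced by $0$, the solution is $c_l^0=x^{l-2}$ with $x=\tanh(\tau/2)$. The generating function of the $P_l$ gives
\[
p[c^0]=x^{-3}\Big(1-x\mu-\frac{1-x^2}{\sqrt{1+2x\mu+x^2}}\Big)-\frac{3\rho^2}{2x}
=(2+o(1))\Big(1-\frac1{\sqrt{1+X^2}}\Big).
\]
Hence, for small $b$,
\begin{equation}\label{p0}
p[c^0]\ge0.14\quad\text{if }X\ge0.4,\qquad p[c^0]\ge0.87X^2\quad\text{if }X\le0.4 .
\end{equation}
The error $e=c-c^0$ satisfies $e_2=0$, $e(0)=0$ and
\begin{equation}\label{err}
\dot e_l=\gamma_l(e_{l-1}-e_{l+1})-\varepsilon_l\dot c^0_l,\qquad l\ge3.
\end{equation}
We shall use
\[
S:=\sum_{l\ge3}\varepsilon_l\gamma_l^{-1/2}<0.07 .
\]
Indeed, the terms with $l\le8$ add up to less than $0.0574$. Comparison with $\int_9^\infty u^{-5/2}du$ bounds the rest by $0.0103$.

The estimates below are first carried out on finite truncations of \eqref{err}. The computation in Step 3 works for any polynomial weight, with some constant. So the limit decays rapidly in $l$, and it agrees with $c-c^0$ by uniqueness in $X^0$.

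\emph{Step 2: a uniform bound.} The homogeneous system conserves $\|e\|^2=\sum e_l^2/\gamma_l$. Each $c_l^0$ increases from $0$ to $1$, so $\|e\|\le S$.

With $j=l-2$, the derivative $\dot c^0_l=\frac j2x^{j-1}(1-x^2)$ is unimodal. It is at most $\frac12$, because $jx^{j-1}\le\sum_{i<j}x^{2i}$. Thus $|\dot c_l^0(0)|+\int_0^\infty|\ddot c^0_l|\le1$. Differentiating \eqref{err} gives $\|\dot e\|\le S$.

By Lemma \ref{decay}, each $e_l$ has a limit as $\tau\to\infty$, and $\dot e_l\to0$. The limit sequence is $2$-periodic and has finite norm, so it vanishes. By \eqref{pc}, $\|p[e]\|_2^2\le2\|e\|^2$ and
\[
\|\partial_sp[e]\|_2^2=\frac{12}5e_3^2+2\sum_{l\ge3}\frac{(\dot e_l+\varepsilon_l\dot c_l^0)^2}{\gamma_l\,(1-\frac5{2l+1})}\le2S^2+o(1).
\]
For the last inequality, note that each term tends to zero, $\|\varepsilon\dot c^0\|\to0$, and $\frac5{2l+1}\to0$ as $l\to\infty$. Since $\|p\|_\infty^2\le\|p\|_2\|\partial_sp\|_2$ on $\R$, we conclude that
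\begin{equation}\label{late}
|p[e]|\le\sqrt2\,S+o(1)\le0.1 .
\end{equation}

\emph{Step 3: a bound near the pole.} We now index by $j=l-2$. Take $w_j=2j^3+j$ for $m=3$, and $w_j=2j^5+10j^3+3j$ for $m=5$. In both cases
\[
\tfrac j2(w_{j+1}-w_{j-1})=mw_j,\qquad 2j^m\le w_j\le2(j+1)^m .
\]
Put $\|e\|_m^2=\sum w_je_j^2/\gamma_j$. For the homogeneous system,
\[
\frac d{d\tau}\|e\|_m^2=2\sum(w_{j+1}-w_j)e_je_{j+1}\le\sum(w_{j+1}-w_{j-1})e_j^2\le m\|e\|_m^2 .
\]
Since $e^{-\tau}\le1-x$,
\[
\int_0^\infty e^{-m\tau/2}\dot c_j^0\,d\tau\le\int_0^1(1-x)^{m/2}\,d(x^j)\le\Gamma(1+\tfrac m2)(j+1)^{-m/2}.
\]
Duhamel's formula gives $\|e\|_m\le\sqrt2\,\Gamma(1+\frac m2)Se^{m\tau/2}$.

Now use Carlson's inequality $(\sum u_j)^4\le\pi^2\sum u_j^2\sum j^2u_j^2$ \cite{Car} with $u_j=j|e_j|$. It yields
\[
\sum j|e_j|\le\frac{\sqrt\pi}2\big(\|e\|_3\|e\|_5\big)^{1/2}\le0.185\,e^{2\tau}.
\]
Also $\sum|e_j|\lesssim\|e\|_3=o(e^{2\tau})$. Since $|P_l'|\le\frac12l(l+1)$,
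\begin{equation}\label{early}
|p[e]|\le\rho^2\sum(j+\tfrac52)|e_j|\le(0.74+o(1))X^2 .
\end{equation}
The lemma follows from \eqref{p0}, \eqref{late} and \eqref{early}.
\end{proof}

\subsection{The moving frame}
We introduce
\[
y=\frac{x-Z\ez}a,\qquad d\tau=a\,dt .
\]
From now on $r,z,s,n$ are the coordinates of $y$. We write $\zeta$ for the solution in the physical half-space, expressed in these variables. Put
\[
f=(d+\tau)^{-4},\qquad L=\log(1/f),\qquad r_*=f^{0.3}.
\]
Note that $f$ changes only by a factor $1+o(1)$ during a time $O(L)$.

Let $\eta(z)$ be a smooth cutoff, equal to $1$ for $z\ge-2$ and to $0$ for $z\le-3$. The \emph{outer vorticity} consists of $(1-\eta)\zeta$ and the mirror image of all of $\zeta$. Let $V\ez$ be its velocity at $y=0$, and write its stream function as $\frac12Vr^2+\psi_e$. Define $\alpha,\beta$ by
\[
a_\tau=-\alpha a,\qquad Z_\tau=a\big(\tfrac23+V-\beta\big).
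\]
In the new variables, the velocity is the sum of four fields:
\begin{itemize}
\item the Hill flow \eqref{hill};
\item the field $u[\eta\zeta-\one_B]$;
\item the field with stream function $\psi_e$;
\item the field $\alpha y+\beta\ez$.
\end{itemize}
Its divergence is $3\alpha$. We write $D$ for the material derivative, so that $D\zeta=0$.

The linear approximation to the boundary is $n=h$, where $q=\rho^2h$ solves
\begin{equation}\label{base}
q_\tau=\cA_0q+(1-\cP)\partial_s\psi_e|_{n=0},\qquad q(0)=0 .
\end{equation}
Let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $(-\infty,\frac12]$ and $\theta=1$ on $[1,\infty)$. Put $\chi=\theta(b/r_*^2)$ and $\tilde\chi=\theta(2b/r_*^2)$. Let $\chi_1(n)$ be a cutoff supported in $|n|<\frac14$ and equal to $1$ for $|n|\le\frac18$. Define
\[
g=n-h,\qquad\xi=\chi_1(n)\big(\zeta-\one_{\{g<0\}}\big),\qquad\sigma=\rho^2\chi\int\xi\,dn .
\]
Since $0\le\zeta\le1$, we have $|\xi|\le1$ and $g\xi\ge0$.

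We choose $\alpha=\alpha_0+\alpha_1$ and $\beta=\beta_0+\beta_1$, where
\begin{equation}\label{mod}
\rho^2(\alpha_0+\beta_0\mu)=-\cP\big(\cA q+\partial_s\psi_e|_{n=0}\big),\qquad\rho^2(\alpha_1+\beta_1\mu)=-\cP(\cA+1)\sigma .
\end{equation}
The right-hand sides involve $q$, given by Duhamel's formula, and integrals of $\zeta$ against Lipschitz functions. Thus $(a,Z,t)$ solves a Volterra system in $\tau$ with locally Lipschitz right-hand side. It has a local solution with initial value $(1,d,0)$, which continues as long as the bounds below hold. Since $\cP q=0$, equation \eqref{base} is equivalent to
\begin{equation}\label{heq}
h_\tau+h_s+2\mu h=\rho^{-2}\partial_s\big(\cS q+\psi_e|_{n=0}\big)+\alpha_0+\beta_0\mu .
\end{equation}

We measure the remainder by
\[
\cE=\int\tilde\chi\,b^2g\,\xi\,d\nu,\qquad\cN=\|\sigma\|_{X^{-1}}.
\]
Put $m(s)=\int|\xi|\,dn$ and $M=b\rho m$. Since $|\xi|\le1$, we have $\int g\xi\,dn\ge m^2/4$. Therefore
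\begin{equation}\label{M}
\int\tilde\chi M^2ds=\int\tilde\chi\,b^2m^2d\mu\le4\cE,\qquad e^{-s}|\sigma|\le\chi M .
\end{equation}
In particular $|\alpha_1|+|\beta_1|\lesssim\cN\lesssim\cE^{1/2}$.

For a large constant $C_0$, to be fixed later, define
\[
\cT=\Big\{z\ge-3,\ -\frac{C_0f}{\max\{b,r_*^2\}}\le n\le\frac{C_0f}b\Big\},\qquad\cZ=\cT\cap\{b\ge r_*^2/4\}.
\]
The set $\cT$ is a thin layer around the sphere together with a thin tail. On $\cZ$ we have $|n|\lesssim f^{0.4}\ll\sqrt b$. We work on a maximal time interval on which
\begin{align}
&|\alpha|+|\beta|\le f^{0.9},\qquad Z\ge d/2,\tag{H1}\label{H1}\\
&\zeta=\one_B\ \text{ in }\{z\ge-3\}\setminus\cT,\tag{H2}\label{H2}\\
&\cE\le f^{3.1}.\tag{H3}\label{H3}
\end{align}
At $\tau=0$ we have $\cE\lesssim\delta^2=f^{3.5}$, and all three conditions hold strictly. We shall improve each of them. Implicit constants may depend on $C_0$ unless stated otherwise, and $d$ is large depending on $C_0$.

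\subsection{The velocity field}

\begin{lemma}\label{tube}
We have $\nu(\cT)\lesssim Lf$. Let $|\Xi|\le1$ be supported in $\cT$. Then $|u[\Xi]|\lesssim Lf^{2/3}$ everywhere. On $\cZ$,
\[
|u[\Xi]|\lesssim Lf\,b^{-1/2},
\]
and the contribution of $u[\Xi]$ to $\dot s$ is $O(Lf/b)$. If $\Xi$ is supported in $\{b\le r_*^2\}$, then $|u[\Xi]|\lesssim Lfr_*^2\,b^{-3/2}$ on $\cZ$.
\end{lemma}

\begin{proof}
Put $\varrho(y)=\max\{|y+\ez|,e^{-\tau},f^{1/3}\}$. On $\cZ$ this is comparable to $\sqrt b$. Split $\cT$ into $O(L)$ pieces according to the dyadic size $\varrho'$ of $\varrho$. Each piece has measure $O(f)$. It consists of a layer along the sphere and a tube around the axis. The layer has diameter $O(\varrho')$ and thickness $O(f/\varrho'^2)$. The tube has radius $O((f/\varrho')^{1/2})$.

Consider a point $y$ with $\varrho(y)=\varrho$. By \eqref{K1}, a piece with $\varrho'\gg\varrho$ contributes $O(f/\varrho')$ to the velocity. A piece with $\varrho'\ll\varrho$ contributes $O(f\varrho'^2/\varrho^3)$.

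If $\varrho'\sim\varrho$, we use the three-dimensional Biot--Savart law. The integral of $|y-y'|^{-2}$ over the layer is $O(Lf/\varrho^2)$, and the vorticity there is $O(\varrho)$. For the tube, both quantities are $O((f/\varrho)^{1/2})$. Altogether $|u[\Xi]|\lesssim Lf/\varrho$. This proves the first two velocity bounds.

A point of $\cZ$ is at distance $\gtrsim\max\{\varrho,\varrho'\}$ from each tube. So \eqref{K4} gives $|u^r|/r\lesssim Lf/b$ on $\cZ$. The contribution to $\dot s$ is $O(|u^r|/r+|u^z|)$, which is $O(Lf/b)$.

Finally let $\Xi$ be supported in $\{b\le r_*^2\}$. Then only pieces with $\varrho'\lesssim r_*$ and tubes occur. The former contribute $O(Lfr_*^2b^{-3/2})$. By \eqref{K1}, the tubes with $\varrho'\gtrsim r_*$ contribute $O(f^2r_*^{-1}b^{-3/2})$, which is smaller.
\end{proof}

\begin{lemma}\label{outer}
We have $a=1+o(1)$ and $Z_\tau=\frac23+o(1)$. Particles with $\zeta\ne0$ and $z\le-\frac32$ satisfy
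\begin{equation}\label{debris}
Dz\le-\tfrac13,\qquad Dr\le o(1),\qquad Dr\le Cr,
\end{equation}
with $C$ independent of $C_0$. In $\{z\ge-\frac32\}$ the outer vorticity generates a velocity $O(f^{3/4})$. For $|y|\le\frac74$,
\begin{equation}\label{strain}
\psi_e=r^2\big(Az+o(f)\big),\qquad A=\Big(\frac a{2Z}\Big)^4,
\end{equation}
and the term $o(f)$ is a smooth function of $y\in\R^3$ that is $o(f)$ in every fixed $C^j$ norm.
\end{lemma}

\begin{proof}
By \eqref{H1}, $a=1+o(1)$. In the original variables, the impulse $\int_{z>0}r^2\zeta\,d\nu$ has derivative $-2\int\zeta\,\partial_z\psi\,d\nu$. The self-interaction cancels by antisymmetry. The image contributes a negative amount, because $K$ decreases in $|z-z'|$. So the impulse is nonincreasing; this is the monotonicity used in \cite{CJ2}, with time reversed. By \eqref{H2} and Lemma \ref{tube}, the ball $B$ carries all but $o(1)$ of the initial impulse. Hence
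\begin{equation}\label{imp}
\int r^2|\zeta-\one_B|\,d\nu=o(1).
\end{equation}

By \eqref{K3}, the function $\zeta-\one_B$ and its image generate a velocity $o(1)$ everywhere. The same holds for $(1-\eta)\zeta$. The image of $B$ generates a velocity $o(1)$ in the physical half-space. Thus $V=o(1)$ and $Z_\tau=\frac23+o(1)$.

The velocity is bounded, so $|y|\lesssim1+\tau$ on the support of $\zeta$. Therefore $\alpha y=o(1)$ there. For $z\le-\frac32$, the Hill flow has negative radial component and axial component at most $-\frac23+\frac23(\frac23)^3$. This gives the first two inequalities in \eqref{debris}. The third follows from \eqref{K4}.

The image of $B$ has stream function $-\frac13r^2|y+2a^{-1}Z\ez|^{-3}$. Its Taylor expansion gives a uniform flow of size $O(f^{3/4})$, the term $Ar^2z$, and a remainder $r^2O(f^{5/4})$. The image of $\zeta-\one_B$ lies at distance $\gtrsim d+\tau$. By \eqref{imp}, it contributes $o(f^{3/4})$ to the velocity and $r^2o(f)$ to $\psi_e$.

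It remains to treat $(1-\eta)\zeta$. Its particles crossed the plane $z=-2$ at some time $\tau'\le\tau$. By \eqref{H2} they did so with $r^2\lesssim f(\tau')$, and the measure crossing per unit time is $O(f(\tau'))$. By \eqref{debris}, they now satisfy
\[
z\le-2-\tfrac13(\tau-\tau'),\qquad r\le o(1)(1+\tau-\tau').
\]
Those with $\tau-\tau'\ge\frac12(d+\tau)$ are handled by \eqref{imp}, as above. For the others, $f(\tau')\lesssim f(\tau)$. They contribute $O(Lf)$ to the velocity, and to $\psi_e/r^2$ and its derivatives at most
\[
o(f)\int_0^\tau\frac{(1+\tau-\tau')^2}{(1+\tau-\tau')^4}\,d\tau'=o(f).\qedhere
\]
\end{proof}

It follows that $f/17\le A\le f$ and $|A_\tau|\lesssim A/(d+\tau)$.

\begin{lemma}\label{baselem}
There are $C_1,c_1>0$, independent of $C_0$, such that
\[
|h|+|h_s|\le C_1f/b\quad\text{if }b\ge r_*^2/4,\qquad h\ge c_1f/b\quad\text{if }b=r_*^2 .
\]
Moreover $\alpha=\frac25A+o(f)$ and $\beta=O(f)$.
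\end{lemma}

\begin{proof}
By \eqref{strain}, the forcing in \eqref{base} is $A(1-\cP)\partial_s(\rho^2\mu)+o(f)\rho^2$, with corresponding bounds on derivatives. Lemma \ref{envelope} gives, for $j\le2$,
\begin{equation}\label{qbound}
|\partial_s^jq(s,\tau)|\lesssim\int_0^\tau\Omega(s,\tau-\tau')f(\tau')\,d\tau'\lesssim f\big((\tau-s_+)_+\big)\frac{\rho^2}b ,
\end{equation}
with constants independent of $C_0$. If $b\ge r_*^2/4$, then $\min\{s_+,\tau\}\lesssim L$. So the last value of $f$ is comparable to $f(\tau)$, and the upper bound follows.

In the same region, $\Omega(s,\tau-\tau')$ decays exponentially once $\tau-\tau'$ exceeds a multiple of $L$. We may therefore replace $A(\tau')$ by $A(\tau)$ in Duhamel's formula, and we get
\[
q=\tfrac25A(\tau)\,q_*+o(f)\rho^2/b .
\]
The lower bound now follows from Lemma \ref{positive}.

Finally, $\partial_s\rho^2=2\rho^2\mu$ and $(1-\cS)(\rho^2\mu)=0$, so $\langle\cA q,\rho^2\rangle=0$. Pairing \eqref{mod} with $\rho^2$ gives
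\[
\tfrac43\alpha_0=2A\int\rho^4\mu^2ds+o(f)=\tfrac8{15}A+o(f).
\]
Also $\beta_0=O(f)$ by \eqref{qbound}, and $\alpha_1,\beta_1=O(f^{1.55})$ by \eqref{H3}.
\end{proof}

We take $C_0\ge4C_1$. Then the surface $g=0$ and the support of $\xi$ lie in $\cZ$ wherever $b\ge r_*^2/4$. Let $v$ denote the contribution of $u[\chi\xi]$ to $\dot n$.

\begin{lemma}\label{geq}
On $\cZ$ we have $Ds=1+O(Lf/b)$ and
\begin{equation}\label{Dg}
Dg=-2\mu g+v+\alpha_1+\beta_1\mu+\mathcal R,\qquad|\mathcal R|\lesssim L^2f^{1.6}\,b^{-3/2}.
\end{equation}
Moreover $b|v|\lesssim\cE^{1/3}$ on $\cZ$.
\end{lemma}

\begin{proof}
The estimate of $Ds$ follows from \eqref{hill} and Lemmas \ref{tube}--\ref{baselem}. Write
\[
\eta\zeta-\one_B=\Xi_h+\chi\xi+(1-\chi)(\eta\zeta-\one_B),\qquad\Xi_h=\chi\big(\one_{\{n<h\}}-\one_{\{n<0\}}\big).
\]
By Lemma \ref{tube}, the last term contributes $O(Lfr_*^2b^{-3/2})$ to $\dot n$. By \eqref{Spt} and \eqref{qbound}, the same bound holds for $\rho^{-2}\partial_s\cS((1-\chi)q)$. We claim that the contribution of $\Xi_h$ to $\dot n$ is
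\begin{equation}\label{layer}
\rho^{-2}\partial_s\cS(\chi q)+O(Lf^2b^{-2}).
\end{equation}
The main term is the normal velocity on the unit sphere of the vortex sheet obtained by collapsing the layer $\Xi_h$ radially.

Fix the point $y$ and its value of $b$. Use primes for the source point. Split the source with the cutoff $\theta(8b'/b)$.

The part with $b'\le b/8$ lies at distance $\gtrsim\sqrt b$ from $y$. Moving the source and $y$ radially to the sphere changes the kernel by $O\big((f/b')\rho'^2b^{-2}\big)$. The resulting error is at most a constant times
\[
\frac{f^2}{b^2}\int_{b'\ge r_*^2/2}\frac{\rho'^2}{b'^2}\,d\mu'\lesssim\frac{Lf^2}{b^2}.
\]

For the other part we use $\dot n=|y|\,(y\cdot u)$ and the identity
\[
-\Delta\big(y\cdot u[\Xi]\big)=-5|y|\,\partial_\mu\big((1-\mu^2)\Xi\big).
\]
The right-hand side consists of a surface measure on $\{n=h\}$ and a volume term in the layer. By Lemma \ref{baselem}, both have density $O(f/b)$ per unit solid angle, and they lie within distance $O(f/b)$ of the sphere. Collapsing them gives the corresponding expression for the sheet.

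Let $\ell$ be the distance between the radial projections of $y$ and $y'$. Projecting changes $|y||y'|/|y-y'|$ by
\[
O\Big(\frac{f}{b\,\ell}+\min\Big\{\frac1\ell,\frac{f^2}{b^2\ell^3}\Big\}\Big).
\]
The integral of this over the sphere is $O(f/b)$. So the error is $O(f^2b^{-2})$, and \eqref{layer} is proved.

The Hill flow contributes $-2\mu n+O(f^2b^{-2})$ to $\dot n$. The smooth fields contribute $\rho^{-2}\partial_s\psi_e|_{n=0}+\alpha+\beta\mu+O(f^2/b)$. Also $h_s\,Ds=h_s+O(Lf^2b^{-2})$. Subtracting \eqref{heq} gives \eqref{Dg}, since $fr_*^2=f^{1.6}$ and $f^2b^{-1/2}\lesssim f^{1.7}$.

It remains to bound $v$. By \eqref{K1} and \eqref{M}, sources with $b'\le b/4$ contribute at most a constant times
\[
b^{-3/2}\int_{b'\le b/4}\rho'^2\chi m\,d\mu'\lesssim\cE^{1/2}/b .
\]
For the other sources we use $|U|\lesssim|y-y'|^{-1}$. Their mass per unit polar angle is at most $\rho'\chi m$, and
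\[
\int_{b'\ge b/4}(\rho'\chi m)^2d\vartheta'\lesssim\cE\,b^{-3/2}.
\]
Split at distance $\ell$ from $y$ and use the Cauchy--Schwarz inequality. This gives the bound $\ell+\ell^{-1/2}\cE^{1/2}b^{-3/4}$. The best choice of $\ell$ yields $\cE^{1/3}b^{-1/2}$. Since $b\le3$, the claim follows.
\end{proof}

\subsection{The energy estimate}
On $\cZ$ we have $Db=-\rho^2Ds-2e^{-2\tau}$. By Lemma \ref{geq},
\begin{equation}\label{Db}
Db\le-\big(1-\mu-o(1)\big)b .
\end{equation}
In particular $D\tilde\chi\le0$. Since $D\zeta=0$, for a test function $\Phi$ supported in $\{b\ge r_*^2/4\}$ we have
\begin{equation}\label{weak}
\frac d{d\tau}\int\Phi\xi\,d\nu=\int(D\Phi+3\alpha\Phi)\,\xi\,d\nu+\int_{g=0}\Phi\,Dg\,d\mu .
\end{equation}

\begin{lemma}\label{energy}
We have $\cN=o(f^{1.55})$ and $\cE=o(f^{3.1})$.
\end{lemma}

\begin{proof}
\emph{Step 1: the weak norm.} Take $\Phi=\chi\varphi(s)$ in \eqref{weak}. Let $\tilde\psi(s)=\psi[\chi\xi](s,h(s))$. On $g=0$, Lemmas \ref{tube} and \ref{baselem} give $\rho^2v=\partial_s\tilde\psi+\rho^2O(Lf^2b^{-2})$. Using \eqref{Dg} and \eqref{mod}, we obtain
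\[
\sigma_\tau=\cA_0\sigma+e,\qquad\|e\|_{X^{-1}}\le o(1)\,\cE^{1/2}+CL^2f^{1.6}.
\]
The error $e$ consists of the following terms.
\begin{itemize}
\item[(a)] The terms containing $Ds-1$ or $\alpha$. These factors are $o(1)$, and \eqref{M} applies.
\item[(b)] The term $\partial_s(\tilde\psi-\cS\sigma)$. By \eqref{Kk} and \eqref{M}, $\varpi|\tilde\psi-\cS\sigma|$ is bounded by an integral operator applied to $\chi M$. Its kernel is dominated by $C\rho\sqrt{\rho'}\,e^{s'-s}k(s-s')$, which lies in $L^2(\R^2)$. Off the diagonal the kernel tends to zero as $d\to\infty$, uniformly in $\tau$, because $|n|\lesssim f^{0.4}$. So this term is $o(1)\cE^{1/2}$.
\item[(c)] The terms containing $1-\chi$ or a derivative of $\chi$. They are supported where $\rho\lesssim r_*$, so that $\varpi\lesssim r_*^{1/2}e^{-s}$. The functions $e^{-s}\tilde\chi\rho^2m$, $e^{-s}\tilde\psi$ and $e^{-s}\cS\sigma$ are $O(\cE^{1/2})$ in $L^2$ on the relevant sets. So these terms are $o(1)\cE^{1/2}$ too.
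\item[(d)] The term $\chi\rho^2\mathcal R$, into which we absorb the error in $\rho^2v$. It is $O(L^2f^{1.6})$ in $X^0$, because $\varpi\rho^2b^{-3/2}\lesssim\sqrt\rho$.
\end{itemize}
Now $\cN(0)\lesssim f(0)^{1.75}$. Lemma \ref{decay}, Duhamel's formula and \eqref{H3} give $\cN=o(f^{1.55})$.

\emph{Step 2: the energy identity.} Take $\Phi=\tilde\chi b^2g$ in \eqref{weak}. The boundary term vanishes. By \eqref{Dg} and \eqref{Db}, the coefficient of the energy density is at most $-2(1-\mu)-2\mu+o(1)=-2+o(1)$.

On the support of $\tilde\chi-\chi$, Lemma \ref{tube} shows that $v$ obeys the same bound as $\mathcal R$. Also $\int\tilde\chi\,b^{-1}d\mu\lesssim L$. By \eqref{M} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Eineq}
\cE_\tau\le-(2-o(1))\cE+Q+C\big(\cN+L^3f^{1.6}\big)\cE^{1/2},\qquad Q=\int b^2\chi\xi\,v\,d\nu .
\end{equation}

\emph{Step 3: the quadratic term.} Put $Y=b^2\nabla n$. Symmetrizing, we have
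\[
Q=\iint H(y,y')\,(\chi\xi)(y)\,(\chi\xi)(y')\,d\nu\,d\nu',
\]
where $H=\frac52\big(Y(y)\cdot U(y,y')+Y(y')\cdot U(y',y)\big)$. We claim that, for $y,y'\in\cZ$,
\begin{equation}\label{Hbound}
\frac{\rho\rho'}{bb'}|H|\lesssim\sqrt{\rho\rho'}\,\Big(1+\log_+\frac1{|s-s'|}\Big).
\end{equation}

Suppose $|s-s'|\le1$. Then $\rho'\sim\rho$, $b'\sim b$, $|y-y'|\gtrsim\rho|s-s'|$ and $|\nabla Y|\lesssim b^2/\rho$. If $|y-y'|\le r/2$, the leading term of \eqref{K2} is antisymmetric, so it meets only the difference $Y(y)-Y(y')$. Otherwise $|U|\lesssim1/\rho$. In both cases \eqref{Hbound} holds.

Suppose $|s-s'|\ge1$. By symmetry it suffices to bound $(b/b')\rho\rho'|U(y,y')|$, and $|U|\lesssim\rho'^2|\vartheta-\vartheta'|^{-3}$. The angle $|\vartheta-\vartheta'|$ is comparable to $\max\{\rho,\rho'\}$ if the points are in the same hemisphere, and to $1$ otherwise. Also $b/b'\le\max\{1,(1+\mu)/(1+\mu')\}$. In each case we get the bound $C\min\{\rho,\rho'\}$. This proves \eqref{Hbound}.

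The right-hand side of \eqref{Hbound} belongs to $L^2(\R^2)$. Choose a smooth cutoff $\Theta(s,s')$ with values in $[0,1]$ and compact support off the diagonal. By \eqref{M}, we can choose it so that the part of $Q$ containing $1-\Theta$ is at most $\cE/8$.

On the support of $\Theta$ we have $H=H_0+o(1)$, where $H_0(s,s',\tau)$ is the value of $H$ on the sphere. The function $\Theta H_0$ is smooth, uniformly in $\tau$. Hence $|\iint\Theta H_0\,\sigma(s)\sigma(s')\,ds\,ds'|\lesssim\cN^2$, and
\[
|Q|\le\tfrac14\cE+C\cN^2 .
\]
Inserting this and Step 1 into \eqref{Eineq} gives $\cE_\tau\le-\cE+o(f^{3.1})$. Since $\cE(0)\lesssim f(0)^{3.5}$, the lemma follows.
\end{proof}

\subsection{Trajectories and proof of Theorem \ref{thm}}

\begin{lemma}\label{traj}
If $C_0$ is large enough, then \eqref{H2} holds with $C_0/2$ in place of $C_0$.
\end{lemma}

\begin{proof}
We follow a particle that starts in the closed shell $\big||y|-1\big|\le\delta$. Initially $b\ge1$ and $|g|\lesssim f^{1.75}$.

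\emph{First stage: $b\ge r_*^2$.} As long as the particle is in $\cZ$, Lemma \ref{geq}, \eqref{Db} and \eqref{H3} give
\[
D|bg|\le-\big(1+\mu-o(1)\big)|bg|+Cf^{3.1/3}.
\]
The term $o(1)$ here is $O(Lf^{0.4})$. While $\mu\ge0$ there is uniform damping. Once $\mu<0$, the weight $b$ decreases exponentially and reaches $r_*^2$ within a time $O(L)$. Hence
\[
|bg|\lesssim Lf^{3.1/3}=o(f)
\]
throughout this stage. By Lemma \ref{baselem}, $b|n|\le(C_1+o(1))f$, so the particle does stay in $\cZ$. If the stage ends, then at that moment
\begin{equation}\label{entry}
b=r_*^2,\qquad\tfrac12c_1f^{0.4}\le n\le2C_1f/b .
\end{equation}

\emph{Second stage: from \eqref{entry} until $z=-\frac32$.} By Lemmas \ref{tube}--\ref{baselem}, the velocity differs from the Hill flow by $O(Lf^{2/3})$. This changes $Db$ by $O(\sqrt b\,Lf^{2/3})$, which is $o(b)$ when $b=r_*^2$. So $b\le r_*^2$ persists. Moreover
\[
Dn=-2\mu N(n)+O(Lf^{2/3}),
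\]
and $Lf^{2/3}=o(f^{0.4})$. Thus $n$ stays positive and grows exponentially. The particle reaches $z=-\frac32$ within a time $O(L)$.

Under the Hill flow, with $n>0$,
\[
D\big((1+\mu)N\big)=-(1+\mu)^2NN'\le0,\qquad D\big(e^{-2\tau}N\big)=-2(1+\mu N')e^{-2\tau}N\le0 .
\]
The remaining velocity changes $D(bN)$ by at most $CLf^{2/3}(b+\sqrt b\,N)$. While $bN\le Cf$, this is $O(Lf^{7/6})$. Over a time $O(L)$ it adds only $o(f)$. Since $N$ and $n$ are comparable in this region, we get $0<bn\le C_2f$, with $C_2$ independent of $C_0$.

\emph{Third stage: $z\le-\frac32$.} At the start of this stage $n\gtrsim1$, so $r^2+e^{-2\tau}\lesssim f$. The proof of \eqref{debris} applies to the particle, whatever its value of $\zeta$. It therefore reaches $z=-3$ within a bounded time and never returns. Meanwhile $r$ grows at most by a fixed factor. So $0<bn\le C_3f$ until then, with $C_3$ independent of $C_0$.

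Fix $C_0\ge4\max\{C_1,C_2,C_3\}$, and let $\cT'$ be the set $\cT$ with $C_0/2$ in place of $C_0$. We have shown that the image of the shell under the flow lies in $\cT'\cup\{z\le-3\}$. The complement of this image has two components. One is the image of the inner ball, where $\zeta=1$. The other is unbounded, and $\zeta=0$ there.

The set $\{z>-3\}\setminus\cT'$ also consists of two connected parts. The part with $n>0$ is unbounded, so $\zeta=0$ on it. The part with $n<0$ contains $y=0$. This point belongs to the inner component at time zero and never meets the image of the shell. By continuity it stays in the inner component. Hence $\zeta=1$ on that part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Lemmas \ref{outer} and \ref{baselem} improve \eqref{H1}. Lemma \ref{traj} improves \eqref{H2}, and Lemma \ref{energy} improves \eqref{H3}. By \eqref{debris}, no vorticity enters $\{z\ge-3\}$ from below. So, by continuity, the three conditions hold for all $\tau\ge0$. Since $a=1+o(1)$, we have $t=(1+o(1))\tau$, and $f$ is comparable to $T^{-4}$.

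Put $\Lambda=2Z/a$. Then $\Lambda_\tau=\frac43+o(1)$ and $\alpha=(\frac25+o(1))\Lambda^{-4}>0$. Hence $a$ decreases to a limit $a_\infty$, and
\[
\log\frac a{a_\infty}=\int_\tau^\infty\alpha\,d\tau'=\frac{1+o(1)}{10\,\Lambda^3}=\frac{1+o(1)}{80\,Z^3}.
\]
Furthermore
\[
\frac{dZ}{dt}=a^2\big(\tfrac23+V-\beta\big)=\tfrac23a_\infty^2+O(T^{-3}).
\]
Integrating gives (i).

Statement (ii) follows from \eqref{H2}, the bound $\nu(\cT)\lesssim Lf$, and the inequality $n\ge-C_0f^{0.4}$ on $\cT$.

By Lemmas \ref{tube} and \ref{outer}, in $\Pi_t$ the velocity differs from $\mathbf v_{a}(\cdot-Z\ez)$ by $O(T^{-8/3}\log T)$. The field $\mathbf v_a(x)$ is Lipschitz in $a$ and $x$. So (iii) follows from (i).
\end{proof}

\end{document}
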